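\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\rk}{rk}

\title{Asymptotically optimal bounds for zero-sum cycles and additive bases in Abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a finite Abelian group $\Gamma$, let $n(\Gamma)$ be the least number of vertices that forces a zero-sum directed cycle in a complete digraph with arc-labels from $\Gamma$. Christoph, Knierim, Martinsson and Steiner showed that $n(\Z_p^d)\le 5d\cdot f(p,d)$, where $f(p,d)$ is the least number of linear bases of $\Z_p^d$ whose union is always an additive basis. We determine $n(\Gamma)$ up to an absolute constant factor for every finite Abelian group: it has the order of the sum of the invariant factors of $\Gamma$. We also prove that $f(p,d)=(1+o(1))p$ as $p\to\infty$, uniformly in $d$. Thus the additive basis conjecture holds asymptotically in its sharp form, which predicts that $p$ bases suffice. The proof works for composite moduli as well. It shows that the Davenport constant of $\Z_q^d$ is $(1+o(1))qd$ as $q\to\infty$, again uniformly in $d$.

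All of these results come from one structural lemma, which lifts a quotient of any generating sequence that is not an additive basis to a configuration of integer vectors with strong rank constraints. Its proof uses singularities of divisors on complex tori.
\end{abstract}
\maketitle

\section{Introduction}

\emph{Zero-sum Ramsey theory} asks how large a group-labelled structure can be if none of its substructures of a given kind has total label zero; see Caro's survey~\cite{Caro}. Its basic parameter is the \emph{Davenport constant} $\mathsf D(\Gamma)$, the least length that forces a sequence in the finite Abelian group $\Gamma$ to have a non-empty zero-sum subsequence. Write $\Gamma=\Z_{m_1}\oplus\dots\oplus\Z_{m_d}$ with $1<m_1\mid\dots\mid m_d$, and put $\mathsf d^*(\Gamma)=\sum_i(m_i-1)$. Repeating the standard generators shows that $\mathsf D(\Gamma)>\mathsf d^*(\Gamma)$.

Alon and Krivelevich~\cite{AK} introduced a version of this problem for cycles. Let $n(\Gamma)$ be the least $n$ such that, however the arcs of the complete digraph on $n$ vertices are labelled from $\Gamma$, the labels on some directed cycle sum to zero. Given a zero-sum-free sequence $g_1,\dots,g_s$, label all arcs leaving vertex $i$ by $g_i$, and all arcs leaving one further vertex by $0$. This gives
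\begin{equation}\label{eq:lower}
n(\Gamma)\ge \mathsf D(\Gamma)+1\ge \mathsf d^*(\Gamma)+2 .
\end{equation}
The bound $n(\Z_q)=O(q\log q)$ of~\cite{AK} was improved to $n(\Gamma)\le8|\Gamma|$ by M\'esz\'aros and Steiner~\cite{MS}. Campbell, Gollin, Hendrey and Steiner~\cite{CGHS} proved $n(\Gamma)\le|\Gamma|+1$ for groups of odd order and announced it in general. For groups of large rank, these bounds can be exponentially larger than~\eqref{eq:lower}. Letzter and Morrison~\cite{LM} proved $n(\Z_p^d)=O(pd(\log d)^2)$ for primes $p$ and asked whether $O(pd)$ is the truth. Christoph, Knierim, Martinsson and Steiner~\cite{CKMS} then showed that
\begin{equation}\label{eq:CKMS}
n(\Z_p^d)\le 5d\cdot f(p,d).
\end{equation}
Here $f(p,d)$ is the least $f$ such that the multiset union of any $f$ linear bases of $\Z_p^d$ is an \emph{additive basis}, meaning that its subset sums, including the empty one, cover the group.

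The additive basis conjecture of Jaeger, Linial, Payan and Tarsi~\cite{JLPT} says that $f(p,d)$ is bounded in terms of $p$. Alon, Linial and Meshulam~\cite{ALM} proved $f(p,d)=O(p\log(2d))$, and made a conjecture that would give $f(p,d)\le p$. Nagy, Pach and Tomon~\cite{NPT} proved a weak version that allows $O(\log p)$ different coefficients, and Yu~\cite{Yu} proved $f(3,d)\le4$. Jafari~\cite{Jaf} showed that $p$ bases suffice when they are spanning trees of a graph.

For the Davenport constant, the classical bound of van Emde Boas and Kruyswijk~\cite{EK} is $q(1+\log(|\Gamma|/q))$, where $q$ is the exponent of $\Gamma$. They conjectured that $\mathsf D(\Z_q^d)=d(q-1)+1$, and Girard~\cite{Gir} confirmed this asymptotically for fixed $d$. Gao, Geroldinger, Wang and Zeng~\cite{GGWZ} recently disproved the conjecture, while proving it when $q$ is large in terms of $d$. Wang~\cite{Wang} obtained the uniform bound $\mathsf D(\Z_q^d)\le\frac{16}5qd$.

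\medskip
\paragraph*{\textbf{Our results.}}
Our first theorem says that~\eqref{eq:lower} has the right order of magnitude for all Abelian groups.

\begin{theorem}\label{thm:cycles}
There is an absolute constant $C$ such that $n(\Gamma)\le C\,\mathsf d^*(\Gamma)$ for every non-trivial finite Abelian group $\Gamma$.
\end{theorem}

The case $\Gamma=\Z_p^d$ answers the question of Letzter and Morrison. The proof rests on an additive basis theorem for arbitrary Abelian groups, Lemma~\ref{lem:general}, which includes the bound $f(p,d)=O(p)$. Our second theorem finds the leading constant in that bound. Put $\delta(q)=14\log\log q/\log q$.

\begin{theorem}\label{thm:sharp}
There is an absolute constant $q_0$ such that the following holds for all integers $q\ge q_0$. Let $\Gamma$ be a finite Abelian group with $q\Gamma=0$. If a sequence in $\Gamma$ has at least
\[(1+\delta(q))\,q\log_q[\Gamma:K]\]
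terms outside $K$ for every subgroup $K$, then it is an additive basis of $\Gamma$.
\end{theorem}

Every generating set has at least $\log_q[\Gamma:K]$ elements outside $K$, while $q-2$ copies of the standard basis of $\Z_q^d$ do not form an additive basis. This gives the following.

\begin{corollary}\label{cor:bases}
For $q\ge q_0$ and every $d$, the union of any $\lceil(1+\delta(q))q\rceil$ generating sets of $\Z_q^d$ is an additive basis. In particular, $f(p,d)=(1+o(1))p$ as $p\to\infty$, uniformly in $d$.
\end{corollary}

By~\eqref{eq:CKMS}, it follows that $n(\Z_p^d)\le(5+o(1))pd$. Theorem~\ref{thm:sharp} also shows that the conjecture of van Emde Boas and Kruyswijk is asymptotically true, with no restriction on the rank.

\begin{corollary}\label{cor:dav}
If $\Gamma\neq0$ is a finite Abelian group with $q\Gamma=0$ and $q\ge q_0$, then $\mathsf D(\Gamma)\le(1+O(\delta(q)))\,q\log_q|\Gamma|$. In particular, $\mathsf D(\Z_q^d)=(1+o(1))qd$ as $q\to\infty$, uniformly in $d$.
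\end{corollary}

We do not settle the exact inequality $f(p,d)\le p$, and we have not tried to optimize $C$ or $q_0$.

Both theorems follow from the structural Lemma~\ref{lem:main}. A generating sequence is an additive basis if a cube of side less than $3$ covers space when translated by the lattice of relations of the sequence. We certify such coverings by Laurent polynomials that have small Newton polytopes and a suitable singularity at the identity of a complex torus. We build the singularity in stages. If the construction fails, then it stops at a subtorus, and the characters of this subtorus supply the integer vectors in the lemma. The key point is that every stage contributes in full to the resulting inequalities (Lemma~\ref{lem:gain}). This is why nothing is lost as the dimension grows.

Several ingredients come from algebraic geometry. Cutting down singular loci in stages goes back to Angehrn and Siu~\cite{AS} and Kawamata~\cite{Kaw}. Averaging over a basis of polynomials is due to Fujita and Odaka~\cite{FO}. The use of bases adapted to two valuations, and the resulting control of minimal centres, follow Abban and Zhuang~\cite{AZ} and Zhuang~\cite{Zh}. A related continuous result is the covering radius bound for lattice zonotopes of Alon, Buci\'c and Davies~\cite{ABD}. To pass from additive bases to cycles we use the triples and the matching lemma of~\cite{CKMS}.

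\section{Notation}

Logarithms without a base are natural. For a lattice $L$, let $\CC[L]$ be the ring of Laurent polynomials with monomials $z^x$, $x\in L$. These are functions on the torus $\T(L)=\operatorname{Hom}(L,\CC^*)$, whose identity is $\one$. A subspace $W$ of $L_\R=L\otimes\R$ is \emph{rational} if it is spanned by vectors of $L$. The subtori of $\T(L)$ are the sets
\[T_W=\{z: z^x=1\text{ for all }x\in L\cap W\}\]
with $W$ rational. We have $\T(L)\cong\T(L\cap W)\times T_W$.

We use standard notions from the theory of singularities~\cite{Kol,Laz}, \emph{always locally at $\one$}. Let $Y\to\T(L)$ be a proper birational morphism with $Y$ smooth, and take a prime divisor on $Y$ whose image contains $\one$. The order of vanishing $v$ along this divisor is a \emph{valuation}. The image is its \emph{centre}, and its \emph{log discrepancy} $a(v)$ is one plus the order of the Jacobian along the divisor. We also allow positive multiples of $v$, with $a$ scaled accordingly, and the zero valuation, which has centre $\T(L)$ and $a=0$. A polynomial $f$ vanishes on the centre exactly when $v(f)>0$, where $v(0)=\infty$.

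A \emph{divisor} is a finite formal sum $\Delta=\sum c_i\dv f_i$ with real $c_i\ge0$ and $0\ne f_i\in\CC[L]$. Put $v(\Delta)=\sum c_iv(f_i)$. Let $P(\Delta)$ be the Minkowski sum $\sum c_iP(f_i)$, where $P(f)$ is the Newton polytope of $f$. The divisor is \emph{log canonical}, or \emph{lc}, if $v(\Delta)\le a(v)$ for all $v$. The centres of the valuations attaining equality are then its \emph{lc centres}. For an lc divisor $\Delta$, put $\lct(\Delta;f)=\sup\{c:\Delta+c\dv f\text{ is lc}\}$ and $\lct(\Delta;0)=0$. We need five known facts.

\begin{enumerate}[(F1)]
\item An lc divisor $\Delta$ has finitely many lc centres, and $\lct(\Delta;f)=0$ if and only if $f$ vanishes on one of them. For $0<\eps<1$, the function $\prod|f_i|^{-2(1-\eps)c_i}$ is integrable near $\one$.
\item If the $c_i$ are fixed and the non-zero polynomials $f_i$ vary in an algebraic family, then the parameters for which $\sum c_i\dv f_i$ is not lc form a Zariski closed set.
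\item If $\Delta$ is lc, then $\lct(\Delta;f+g)\le\lct(\Delta;f)+\lct(\Delta;g)$.
\item Consider a product of tori $\T_1\times\T_2$. A valuation $v$ on $\T_1$ extends to the product, with the same log discrepancy, by taking the minimum over the coefficients of the monomials of $\T_2$. A divisor on $\T_1$ is lc if and only if its pullback is, and their lc centres correspond under $Z\mapsto Z\times\T_2$. Suppose that $v$ is integer-valued and that $\omega$ is the order of vanishing along $\T_1\times T$, where $T\subseteq\T_2$ is a subtorus of codimension $\rho$. Then for each rational $\eps>0$ there is a valuation $v_\eps$ with $v_\eps\ge v+\eps\omega$ on polynomials and $a(v_\eps)=a(v)+\eps\rho$.
\item Let $\varphi$ be plurisubharmonic on a pseudoconvex open subset of $\CC^N$, and let $\eps>0$. Every $\bar\partial$-closed $(0,1)$-form $\alpha$ with $\int|\alpha|^2e^{-\varphi}(1+|z|^2)^{2-\eps}<\infty$ equals $\bar\partial u$ for some $u$ with $\int|u|^2e^{-\varphi}(1+|z|^2)^{-\eps}<\infty$.
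\end{enumerate}

Facts (F1) and (F4) are read off from a log resolution~\cite{Kol}; the valuation $v_\eps$ is the monomial extension of $v$ giving weight $\eps$ to each of $\rho$ local equations of $T$. Fact (F2) is the semicontinuity theorem~\cite[Section~9.5.D]{Laz}. Real coefficients may be replaced there by slightly smaller rational ones, because the parameter space has a finite stratification with simultaneous log resolutions. Fact (F5) is H\"ormander's estimate~\cite[Theorem~4.2.6]{Hor}.

Fact (F3) follows from the summation formula for multiplier ideals~\cite{JM},
\[\mathcal J(\Delta;(f,g)^c)=\sum_{s+t=c}\mathcal J(\Delta+s\dv f+t\dv g).\]
Indeed, a sum of ideals is trivial at $\one$ only if some summand is. Apply this to rational divisors increasing strictly to $\Delta$, and pass to the limit on a fixed log resolution.

For a finite-dimensional space $V\subseteq\CC[L]$, let $v(V)$ be the maximum of $\sum_i v(f_i)$ over all bases $(f_i)$ of $V$. A basis is \emph{adapted} to a filtration if it contains a basis of each subspace in the filtration. The maximum is attained by every basis adapted to the subspaces $\{f:v(f)\ge t\}$. By elementary linear algebra, any two filtrations have a common adapted basis. For a finite set $A\subseteq L$, we write $V_A$ for the span of $\{z^x:x\in A\}$.

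\begin{definition}[system]
A \emph{system} $\cS$ is a finite list of \emph{blocks}, which are non-empty finite subsets of $L$, and of \emph{binomials} $1-z^x$ with $x\ne0$. Each item has a non-negative weight. A \emph{member} of $\cS$ is a divisor obtained as follows: a block $A$ of weight $c$ contributes $\frac c{|A|}\sum_i\dv f_i$ for some basis $(f_i)$ of $V_A$, and a binomial of weight $c$ contributes $c\dv(1-z^x)$.

Let $v(\cS)$ be the maximum of $v(\Delta)$ over all members. We call $\cS$ \emph{lc} if all its members are lc, and we then call $v$ \emph{tight} if $v(\cS)=a(v)$. Let $P(\cS)$ be the weighted Minkowski sum of the convex hulls of the blocks and the segments $[0,x]$. Finally, $\cS$ is \emph{transversal} to $W$ if the points of each block are distinct modulo $W$ and no binomial has $x\in W$.
\end{definition}

We add systems by concatenation and scale them by scaling the weights. Both $v(\cS)$ and $P(\cS)$ are linear under these operations. Note that \emph{for any two valuations, some member attains both maxima}.

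\section{Proof of the main results}

We start with two statements about a single divisor. The first is standard.

\begin{lemma}\label{lem:centre}
Every lc divisor $\Delta$ has a smallest lc centre. Moreover, let $\Delta'=\sum c_i\dv f_i'$ and $\Delta''=\sum c_i\dv f_i''$, where every $f_i'-f_i''$ vanishes on an lc centre of $\Delta$. If $\Delta+\Delta'$ is lc, then so is $\Delta+\Delta''$, and they have the same smallest lc centre.
\end{lemma}
\begin{proof}
By (F1), the set $\{f:\lct(\Delta;f)=0\}$ is the union of the finitely many prime ideals of the lc centres. By (F3) it is an ideal, so by prime avoidance it is one of these primes. This proves the first assertion.

For the second, change one polynomial at a time. Let $\Theta$ be the sum of $\Delta$ and the terms that are not being changed. Then $\Theta$ is lc, and every lc centre of $\Delta$ is an lc centre of $\Theta$. So $\lct(\Theta;f_i'-f_i'')=0$, and (F3) gives $\lct(\Theta;f_i')=\lct(\Theta;f_i'')$. Hence the change preserves log canonicity. Adding $\eps\dv h$ to both $\Delta'$ and $\Delta''$ now shows that the same polynomials $h$ have threshold zero for the two sums.
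\end{proof}

The second connects singularities to lattice coverings.

\begin{lemma}\label{lem:cover}
If $\Delta$ is lc and $\{\one\}$ is an lc centre of $\Delta$, then $P(\Delta)+L=L_\R$.
\end{lemma}
\begin{proof}
We may assume $L=\Z^N$ with $N\ge1$. Write $\Delta=\sum c_i\dv f_i$, and take $v$ with centre $\{\one\}$ and $v(\Delta)=a(v)$. Fix $b\in\R^N$ and $0<\eps<1$. Put $\kappa=\eps a(v)/\min_jv(z_j-1)$ and
\[\varphi=2(1-\eps)\sum_ic_i\log|f_i|+2\kappa\log|z-\one|+2\sum_j(b_j+1)\log|z_j|.\]
This function is plurisubharmonic on the pseudoconvex set $(\CC^*)^N$. By (F1), $e^{-\varphi}$ is locally integrable on a punctured neighbourhood of $\one$. It is not integrable near $\one$: after pulling back and multiplying by the squared Jacobian, it behaves like $|t|^{-2}$ along the prime divisor $\{t=0\}$ defining $v$.

Let $\chi$ be a smooth function of small compact support that equals $1$ near $\one$. Apply (F5) to $\bar\partial\chi$ to obtain $u$. Then $F=\chi-u$ is holomorphic on $(\CC^*)^N$, and $F\ne0$ because $|\chi|^2e^{-\varphi}$ is not integrable.

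Let $K=b+(1-\eps)P(\Delta)+(\kappa+\eps)[0,1]^N$, let $h_K$ be its support function, and write $z_j=e^{y_j+i\theta_j}$. Then
\[\varphi+\eps\log(1+|z|^2)\le2h_K(y)+2\sum_jy_j+O(1).\]
It follows that $\int|F|^2e^{-2h_K(y)}\,dy\,d\theta<\infty$. If $z^x$ occurs in the Laurent series of $F$, then Parseval's identity gives $\int e^{2\langle x,y\rangle-2h_K(y)}\,dy<\infty$, which forces $x\in K$. Letting $\eps\to0$, we find a lattice point in $b+P(\Delta)$. Since $b$ was arbitrary, the lemma follows.
\end{proof}

For a system, the smallest centre is always a subtorus.

\begin{lemma}\label{lem:torus}
Let $\cS$ be an lc system. Among the centres of tight valuations there is a smallest one, and it equals $T_W$ for a rational subspace $W=W(\cS)$. Moreover:
\begin{enumerate}[(a)]
\item some tight valuation is the extension of a valuation on $\T(L\cap W)$ with centre $\{\one\}$;
\item some translate of $P(\cS)$ contains a polytope $P'\subseteq W$ with $P'+(L\cap W)=W$.
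\end{enumerate}
\end{lemma}
\begin{proof}
Every lc centre of a member is the centre of a tight valuation. Choose a tight $v_0$ whose centre $Z$ has minimum dimension. Given another tight $v$, choose a member that attains the maximum for both. Its smallest lc centre lies in $Z$, so it equals $Z$. Hence $Z$ lies in the centre of $v$.

For $t\in Z$, the valuation $v_t(f)=v_0(f(t^{-1}z))$ has centre $t^{-1}Z\ni\one$ and log discrepancy $a(v_0)$. Each space $V_A$ is translation invariant. A binomial with positive $v_0$-value vanishes at $t$, so it is unchanged by this translation. Thus $v_t(\cS)\ge v_0(\cS)$, and $v_t$ is tight. This gives $Z\subseteq t^{-1}Z$, and equality holds by dimension. So $Z$ is an irreducible closed subgroup, that is, $Z=T_W$ for some rational $W$.

Choose a homomorphism $\lambda:L\to\Z$ that vanishes on $L\cap W$ and separates any two points of a block that differ modulo $W$. In each $V_A$, take a basis adapted both to $v_0$ and to the filtration by lowest $\lambda$-degree. For a basis element $f=\sum\alpha_xz^x$ of lowest $\lambda$-degree $j$, put
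\[f_s=\sum\alpha_xs^{\lambda(x)-j}z^x\qquad(s\in\CC).\]
These polynomials form a basis for every $s$, including $s=0$. Let $\Delta_s$ be the corresponding member with the binomials having $x\notin W$ deleted. It is lc.

The deleted binomials have $v_0$-value zero, so $T_W$ is an lc centre of $\Delta_1$. The same holds for every $s\ne0$, since $\Delta_s$ is then a translate of $\Delta_1$ by an element of $T_W$. Thus, if $h\ne0$ vanishes on $T_W$ and $\eps>0$, the divisor $\Delta_s+\eps\dv h$ is not lc for $s\ne0$. By (F2) it is not lc for $s=0$ either. Hence the smallest lc centre of $\Delta_0$ lies in $T_W$.

Each $f_0$ is a monomial times an element of $\CC[L\cap W]$. After removing these monomials, $\Delta_0$ becomes a divisor on $\T(L\cap W)$. By (F4), this divisor is lc and has $\{\one\}$ as an lc centre. This proves (a), and Lemma~\ref{lem:cover} gives (b).
\end{proof}

Next we show that a system can be enlarged in the directions transversal to its subspace.

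\begin{lemma}\label{lem:grow}
Let $\cS$ be an lc system, let $W=W(\cS)$, and let $\cG$ be a system transversal to $W$.
\begin{enumerate}[(a)]
\item The system $\cS+t\cG$ is lc for all sufficiently small $t>0$.
\item Suppose that $\cS+\cG$ is lc. Then $W(\cS+\cG)\supseteq W$. If $\cG'$ arises from $\cG$ by moving each point of each block by some vector of $L\cap W$, then $\cS+\cG'$ is lc and $W(\cS+\cG')=W(\cS+\cG)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Consider the variety of all choices of bases for a member $\Delta$ of $\cS$ and a member $\Delta'$ of $\cG$. By (F2), the choices for which $\Delta+t\Delta'$ is not lc form a closed set $Y_t$. These sets shrink as $t$ decreases. Distinct characters of $T_W$ are linearly independent, so no polynomial in $\Delta'$ vanishes on $T_W$. All lc centres of $\Delta$ contain $T_W$. Applying (F1) to the product of the polynomials in $\Delta'$ gives $\bigcap_{t>0}Y_t=\emptyset$. As the Zariski topology is Noetherian, some $Y_t$ is empty.

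(b) Let $v_0$ be tight for $\cS$ with centre $T_W$. It remains tight for $\cS+\cG$, which gives the inclusion. Given any valuation $v$, choose a member $\Delta$ of $\cS$ attaining the maximum for both $v$ and $v_0$, and a member $\Delta''$ of $\cG'$ attaining it for $v$. Moving the exponents back turns $\Delta''$ into a member $\Delta'$ of $\cG$ whose polynomials have the same restrictions to $T_W$. By Lemma~\ref{lem:centre}, $\Delta+\Delta''$ is lc, so $v(\cS+\cG')\le a(v)$. If equality holds, the same lemma shows that the centre of $v$ contains the smallest lc centre of $\Delta+\Delta'$, and hence contains $T_{W(\cS+\cG)}$. So $W(\cS+\cG')\subseteq W(\cS+\cG)$, and the reverse inclusion follows by symmetry.
\end{proof}

The following lemma extracts inequalities from an lc system. Every block contributes, including those that were used to cut the centre down to $T_W$.

\begin{lemma}\label{lem:gain}
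Let $\cS$ be an lc system, let $W=W(\cS)$, let $\pi:L_\R\to L_\R/W$ be the projection, and put $\Lambda=\pi L$. Let $U\subseteq\Lambda_\R$ be a rational subspace, and let $\omega$ be the order of vanishing along $T_U\subseteq\T(\Lambda)$.

For each block $A$, choose a map $\phi:\Lambda\to L$ with $\pi\phi=\mathrm{id}$, not necessarily additive. Choose also disjoint subsets of $A$ of the form $x_\alpha+\phi(Q_\alpha)$, with $x_\alpha\in L\cap W$ and $Q_\alpha\subseteq\Lambda$. Define the \emph{gain} of $A$ as $\frac1{|A|}\sum_\alpha\omega(V_{Q_\alpha})$. The gain of a binomial $1-z^x$ is $1$ if $0\ne\pi x\in U$, and $0$ otherwise. Then the weighted sum of all gains is at most $\dim U$.
\end{lemma}
\begin{proof}
Fix a splitting $L=(L\cap W)\oplus\Lambda$ and write monomials as $u^xt^y$. Let $v$ be the tight valuation from Lemma~\ref{lem:torus}(a), scaled to be integer-valued. Then $v(u^w-1)\ge1$ for all $w\in L\cap W$. Extend $\omega$ to the product torus, and let $v_\eps$ be given by (F4) for a sufficiently small rational $\eps>0$.

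Consider a block $A$ and write $\phi(y)=w(y)+y$. Let $A'=\{x+y:x+\phi(y)\in A\}$, where $x\in L\cap W$ and $y\in\Lambda$. Let $\iota:V_{A'}\to V_A$ be the linear bijection $u^xt^y\mapsto u^{x+w(y)}t^y$. Comparing the coefficients of each $t^y$, we see that $v(\iota f)=v(f)$ and $v(\iota f-f)\ge v(f)+1$. Since $\omega$ is bounded on $V_{A'}\setminus\{0\}$ and $\eps$ is small,
\[v_\eps(\iota f)\ge\min\{v_\eps(f),v(f)+1\}\ge v(f)+\eps\omega(f)\qquad(0\ne f\in V_{A'}).\]
Sum this over a basis of $V_{A'}$ adapted to both $v$ and $\omega$. As $V_{A'}$ contains $\bigoplus_\alpha u^{x_\alpha}V_{Q_\alpha}$, we get
\[v_\eps(V_A)\ge v(V_{A'})+\eps\omega(V_{A'})\ge v(V_A)+\eps\sum_\alpha\omega(V_{Q_\alpha}).\]
A binomial $1-u^wt^y=(1-u^w)+u^w(1-t^y)$ with $0\ne y\in U$ has $v$-value $0$ and $v_\eps$-value at least $\eps$. For the other binomials we use $v_\eps\ge v$. If $g$ is the weighted sum of the gains, it follows that
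\[a(v)+\eps g=v(\cS)+\eps g\le v_\eps(\cS)\le a(v_\eps)=a(v)+\eps\dim U.\qedhere\]
\end{proof}

We estimate gains by counting monomials.

\begin{lemma}\label{lem:count}
Fix $b,h\ge1$ and let $m\to\infty$. Let $Q\subseteq\Z^b$ be finite with $|Q|\ge(1-o(1))m^b/h$, and let $\omega$ be the order of vanishing at $\one$. Then
\[\frac{\omega(V_Q)}{m|Q|}\ge\frac be\,h^{-1/b}-o(1).\]
If $Q$ lies in a translate of $[0,m]^b$, then this ratio is also at least $\frac b2-\sqrt{\frac b2\log h}-o(1)$.
\end{lemma}
\begin{proof}
Translate $Q$ into $\Z_{\ge0}^b$, and into $\{0,\dots,m\}^b$ in the second case. Expand in the variables $z_i-1$ and fix a monomial order that refines degree. Gaussian elimination gives a basis of $V_Q$ with distinct lowest monomials. Their exponents form a set $Q^*\subseteq\Z_{\ge0}^b$ of size $|Q|$, and $\omega(V_Q)/|Q|$ is at least the average degree in $Q^*$.

Only $\binom{j+b}b$ exponents have degree at most $j$. The average degree is therefore at least $(1-o(1))\frac b{b+1}(b!\,|Q|)^{1/b}$. The inequality $b!\ge((b+1)/e)^b$ gives the first bound.

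In the second case, $Q^*$ is a subset of $\{0,\dots,m\}^b$ of density at least $1/h-o(1)$. Write its average degree as $m(b/2-\xi)$. Jensen's inequality and Hoeffding's lemma give $(1/h-o(1))e^{s\xi}\le e^{s^2b/8}$ for all $s>0$. Optimizing over $s$ gives $\xi\le\sqrt{(b/2)\log h}+o(1)$.
\end{proof}

We can now prove the structural lemma. The rest of the paper uses only its statement.

\begin{lemma}\label{lem:main}
Let $(g_i)_{i\in E}$ be a finite sequence that generates an Abelian group $\Gamma$ but is not an additive basis, and let $q\ge1$ satisfy $q\Gamma=0$. Let $\mu$, $\nu$ and $c_R$ $(R\subseteq E)$ be non-negative numbers with
\[\mu+\nu+\sum_{R\ni i}c_R<3\qquad\text{for all }i\in E.\]
Then there are an integer $k\ge1$, vectors $(\bar e_i)_{i\in E}$ generating $\Z^k$, a quotient $\bar\Gamma$ of $\Gamma$, and a homomorphism $\Z^k\to\bar\Gamma$ sending each $\bar e_i$ to the image of $g_i$, with the following property.

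Let $S=\{i:\bar e_i\ne0\}$, and let $\rk F$ be the rank of $(\bar e_i)_{i\in F}$. Let $H(b)$ be the largest order of a subgroup of $\bar\Gamma$ generated by $b$ elements. Put $\Psi(b)=\frac beH(b)^{-1/b}$ and $\Psi(0)=0$. Then, for every $F\subseteq S$,
\begin{align}
\mu|F|&\le q\rk F,\label{eq:A}\\
\sum_Rc_R\,\Psi(\rk(R\cap F))&\le\rk F,\label{eq:B}\\
\nu\Bigl(\tfrac k2-\sqrt{\tfrac k2\log|\bar\Gamma|}\Bigr)&\le k.\label{eq:C}
\end{align}
\end{lemma}
\begin{proof}
Let $L$ be the kernel of the map $\Z^E\to\Gamma$ given by $e_i\mapsto g_i$. No axis-parallel cube $\mathcal Q$ of side less than $3$ satisfies $\mathcal Q+L=\R^E$. Otherwise its translate centred at $(\frac12,\dots,\frac12)$ would meet every coset of $L$ in $\Z^E$, although all its integer points lie in $\{0,1\}^E$.

Let $\mathcal W$ be the finite set of proper subspaces of $\R^E$ spanned by subsets of $L\cap[-3,3]^E$. Write $\pi_W$ for the projection modulo $W$. Fix a small $\eta>0$ and let $m$ be a large integer. All asymptotic notation in this proof refers to $m\to\infty$. It is uniform, since only finitely many subspaces and subsets of $E$ are involved.

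\smallskip\noindent\emph{Step 1: building a system.}
For each $W\in\mathcal W$, choose $B_W\subseteq E$ such that $(\pi_We_i)_{i\in B_W}$ is a basis of $\R^E/W$. Consider the following boxes in $\R^E$:
\[K_W=[0,1]^{B_W},\qquad K_R=[0,1]^R+[0,\eta]^E\quad(R\subseteq E).\]
For each of these boxes $K$, form a block by taking one preimage in $L$ of every point of $\pi_WL\cap m\pi_WK$. Since $L\cap W$ spans $W$, we can take the preimages within distance $O(1)$ of $mK$. Let $\cG_W$ consist of these blocks, with weights $\nu/m$ and $c_R/m$ respectively, and of the binomials $1-z^{qe_i}$ with $e_i\notin W$, each of weight $\mu/q$. This system is transversal to $W$. For small $\eta$ and large $m$, all polytopes $P(\cG_W)$ lie in one axis-parallel cube $\mathcal Q\ni0$ of side less than $3$.

Start with the empty system $\cS_0$. Suppose that $\cS_j=\sum_{l<j}t_l\cG_{W_l}$ is lc, where $\sum_{l<j}t_l\le1$, and put $W_j=W(\cS_j)$. As $P(\cS_j)\subseteq\mathcal Q$, Lemma~\ref{lem:torus}(b) shows that $W_j$ is proper. The lattice translates of the polytope $P'$ from that lemma cover the connected space $W_j$, and two translates that meet differ by a vector in $[-3,3]^E$. Such vectors therefore generate $L\cap W_j$, so $W_j\in\mathcal W$.

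If $\sum_{l<j}t_l=1$, stop. Otherwise choose $t_j\le1-\sum_{l<j}t_l$ as large as possible such that $\cS_{j+1}=\cS_j+t_j\cG_{W_j}$ is lc. The maximum exists because being lc is a closed condition on the weights. By Lemma~\ref{lem:grow}, $W_{j+1}\supseteq W_j$, and the inclusion is strict unless the total weight has reached $1$. So the process ends with an lc system
\[\cS=\sum_jt_j\cG_{W_j},\qquad\sum_jt_j=1,\]
whose subspace $W=W(\cS)\in\mathcal W$ contains every $W_j$.

Some $W$ occurs for infinitely many $m$, and we restrict to these values. Put $\pi=\pi_W$, $\bar e_i=\pi e_i$ and $\Lambda=\pi L$. Identify $\pi\Z^E$ with $\Z^k$, and put $\bar\Gamma=\Z^k/\Lambda$.

\smallskip\noindent\emph{Step 2: changing the preimages.}
We no longer need to control $P(\cS)$. For each $j$, fix an additive section $\sigma_j:\pi_{W_j}L\to L$ and replace each block $A$ of $\cG_{W_j}$ by $\sigma_j(\pi_{W_j}A)$. We do this in decreasing order of $j$. At each step the initial part $\cS_j$ is unchanged, and the rest of the system is transversal to $W_j$. By Lemma~\ref{lem:grow}(b), the system remains lc and its subspace remains $W$.

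\smallskip\noindent\emph{Step 3: computing the gains.}
Fix $F\subseteq S$. We apply Lemma~\ref{lem:gain} with $U$ spanned by $(\bar e_i)_{i\in F}$. For each $i\in F$, the binomial $1-z^{qe_i}$ occurs at every stage and has gain $1$. Since all gains are non-negative, \eqref{eq:A} follows.

Now consider the block of stage $j$ that comes from a box $K$. Write $\pi'=\pi_{W_j}$, $L'=\pi'L$ and $K'=\pi'K$, so that the block is $\sigma_j(L'\cap mK')$. If $K=K_R$, let $B$ be a maximal subset of $R\cap F$ with $(\bar e_i)_{i\in B}$ independent. If $K=K_{W_j}$, we use the block only when $F=S$, and we choose $B\subseteq B_{W_j}$ such that $(\bar e_i)_{i\in B}$ is a basis of $\R^k$. We may assume that $b=|B|\ge1$. In both cases $K'$ is full-dimensional and has $\pi'[0,1]^B$ as a Minkowski summand. The lattice $\Lambda_B=\Lambda\cap\pi\Z^B$ has some index $h\le H(b)$ in $\pi\Z^B\cong\Z^b$.

Choose a linear section $\lambda:\R^E/W\to\R^E/W_j$ with $\lambda\bar e_i=\pi'e_i$ for $i\in B$. For each $y\in\Lambda$, choose a preimage $\phi'(y)\in L'$ within distance $O(1)$ of $\lambda y$. Put $L_0=L'\cap\pi'W$. The lattice $L''=L_0\oplus\lambda\Lambda$ has the same covolume as $L'$, and
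\[x+\lambda y\longmapsto x+\phi'(y)\qquad(x\in L_0,\ y\in\Lambda)\]
is a bijection $L''\to L'$ that moves points by $O(1)$. Hence there is a translate $K^-$ of $(m-O(1))K'$ such that $L''\cap K^-$ is mapped into $L'\cap mK'$. Its image contains all but an $o(1)$ fraction of that set.

Partition $L''\cap K^-$ according to the cosets of $\lambda\Lambda_B$. Each part has the form $x+\lambda Q$, where $x\in L_0$ and $Q$ lies in a coset of $\Lambda_B$. Every point of $K^-$ lies in a translate of $(m-O(1))\pi'[0,1]^B$ contained in $K^-$. Thus $|Q|\ge(1-o(1))m^b/h$. If $K=K_{W_j}$, then $K^-$ is a parallelepiped whose edge directions include those indexed by $B$, so $Q$ also lies in a translate of $\pi[0,m]^B$.

With $\phi=\sigma_j\phi'$, the sets $\sigma_jx+\phi(Q)$ are disjoint and cover all but an $o(1)$ fraction of the block. Translating $Q$ into $\Lambda_B$ does not change $\omega(V_Q)$. Since $\Lambda_B\subseteq U$, the valuation $\omega$ agrees on $\CC[\Lambda_B]$ with the order at $\one$ in $\CC[\Z^b]$: both assign to $\sum\alpha_yz^y$ the order of $\sum\alpha_ye^{\langle y,\xi\rangle}$ at $\xi=0$. Lemma~\ref{lem:count} therefore applies. The gain of the block is at least
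\[\bigl(\Psi(\rk(R\cap F))-o(1)\bigr)m\quad\text{if }K=K_R,\qquad
\Bigl(\tfrac k2-\sqrt{\tfrac k2\log|\bar\Gamma|}-o(1)\Bigr)m\quad\text{if }K=K_{W_j}.\]
The corresponding weights are $t_jc_R/m$ and $t_j\nu/m$. Summing over the blocks and letting $m\to\infty$ gives~\eqref{eq:B} and~\eqref{eq:C}.
\end{proof}

We will take the weights $c_R$ from random subsets. A \emph{$\theta$-random} subset contains each element independently with probability $\theta$. The next lemma is a version of a familiar sampling argument; compare~\cite{KKT}.

\begin{lemma}\label{lem:sample}
Let $F$ maximize $|F|-\tau\rk F$ among the subfamilies of a finite family of vectors, where $\tau>0$. If $R$ is $\theta$-random with $0<\theta\le1$, then $\mathbb E\rk(R\cap F)\ge\frac{\theta\tau}{1+\theta\tau}\rk F$.
\end{lemma}
\begin{proof}
Let $X$ count the elements of $F$ outside the span of $R\cap F$. Maximality gives $X\ge\tau(\rk F-\rk(R\cap F))$. At most $\rk(R\cap F)$ elements $i\in R\cap F$ lie outside the span of $(R\cap F)\setminus\{i\}$, and their expected number is at least $\theta\,\mathbb EX$. Combining these inequalities proves the lemma.
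\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The hypothesis implies that the sequence generates $\Gamma$. Suppose that it is not an additive basis. Put
\[\delta=\delta(q),\qquad\eps=\frac1{\log q},\qquad\tau=\frac{\eps^4q}{18},\qquad\theta=\frac1{\eps\tau}.\]
For large $q$ we have $\theta\le1$. Apply Lemma~\ref{lem:main} with $\mu=1-3\eps$ and $\nu=2+\eps$, and with $c_R$ equal to $\eps/\theta$ times the probability that a $\theta$-random subset of $E$ equals $R$. The total at each index is $3-\eps$.

Define $r>0$ by $|S|=(1+\delta)qr$. The terms indexed outside $S$ vanish in $\bar\Gamma$, so the hypothesis gives $|\bar\Gamma|\le q^r$. By~\eqref{eq:C},
\[k\le2(2+\eps)^2\eps^{-2}\log|\bar\Gamma|\le18\eps^{-3}r.\]
Hence $\tau k\le\eps|S|$. Let $F\subseteq S$ maximize $|F|-\tau\rk F$. Then $|F|\ge|S|-\tau k\ge(1-\eps)|S|$. Put $b=\rk F/(1+\eps)$. By~\eqref{eq:A}, for large $q$,
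\[b\ge(1-5\eps)(1+\delta)r\ge\frac r{1-\delta/2}.\]
We have $\Psi(x)\ge\frac xeq^{-r/x}$, and the right side extends to a convex increasing function on $[0,\infty)$. So~\eqref{eq:B}, Lemma~\ref{lem:sample} and Jensen's inequality give
\[2b\ge\rk F\ge\frac\eps\theta\cdot\frac be\,q^{-r/b}\ge\frac{\eps^6q^{\delta/2}}{18e}\,b=\frac{\log q}{18e}\,b.\]
This is a contradiction for large $q$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dav}]
Let $m=(1+\delta(q))q+\log_2q$, and take a sequence with more than $m\log_q|\Gamma|$ terms. Choose a minimal subgroup $\Gamma'$ containing more than $m\log_q|\Gamma'|$ terms, and let $g$ be one of these terms. For every proper subgroup $K$ of $\Gamma'$, the number of terms in $\Gamma'\setminus K$ exceeds
\[m\log_q[\Gamma':K]\ge(1+\delta(q))q\log_q[\Gamma':K]+1.\]
By Theorem~\ref{thm:sharp}, the terms in $\Gamma'$ other than $g$ form an additive basis of $\Gamma'$. Some of them sum to $-g$, and together with $g$ they form a non-empty zero-sum subsequence.
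\end{proof}

When the invariant factors have different sizes, we need random subsets at many scales. From now on, $C_0=10^9$.

\begin{lemma}\label{lem:general}
Let $\Gamma$ be a finite Abelian group, and let $1=n_0<n_1<\dots<n_t$ be integers with $t\ge1$ and $n_t\Gamma=0$. Suppose that a sequence in $\Gamma$ is partitioned into parts $E_1,\dots,E_t$. Suppose also that each $E_\ell$ is partitioned into $C_0n_\ell$ possibly empty subsequences, each generating a subgroup that contains $n_{\ell-1}\Gamma$. Then the sequence is an additive basis of $\Gamma$.
\end{lemma}
\begin{proof}
The part $E_1$ generates $\Gamma$. Suppose that the conclusion fails. We apply Lemma~\ref{lem:main} with $q=n_t$, $\mu=0$, $\nu=5/2$ and the following weights. Put $\tau_{\ell,j}=4\cdot10^7n_\ell8^{-j}$ for integers $j\ge0$. Each pair $(\ell,j)$ with $\tau_{\ell,j}\ge1$ contributes to $c_R$ the amount $2^{-j}\tau_{\ell,j}/5$ times the probability that a $(1/\tau_{\ell,j})$-random subset of $E_\ell$ equals $R$. The total at each index is at most $5/2+2/5<3$.

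By~\eqref{eq:C} we have $k\le50\log|\bar\Gamma|$, so $\bar\Gamma\ne0$. Let $y_1\ge\dots\ge y_s\ge2$ be its invariant factors. Choose $r$ to maximize $r^2y_r$, and put $M=r\sqrt{y_r}$. Then $y_1\cdots y_b\le(M^b/b!)^2$ for $b\le s$. In particular, $|\bar\Gamma|\le e^{2M}$ and $k\le100M$. For $1\le b\le k$, it follows that
\[H(b)=y_1\cdots y_{\min(b,s)}\le\Bigl(\frac{(100M)^b}{b!}\Bigr)^2\le\Bigl(\frac{300M}b\Bigr)^{2b},
\qquad\text{so}\qquad\Psi(b)\ge\frac{b^3}{2.5\cdot10^5M^2}.\]

Choose $\ell$ with $n_{\ell-1}<y_r\le n_\ell$, and write $\tau_j=\tau_{\ell,j}$. Let $F_j\subseteq E_\ell\cap S$ maximize $|F|-\tau_j\rk F$, and put $\rho_j=\rk F_j$. If $\tau_j\ge1$, then~\eqref{eq:B}, Lemma~\ref{lem:sample} and Jensen's inequality give
\[\frac{2^{-j}\tau_j}5\cdot\frac{(\rho_j/2)^3}{2.5\cdot10^5M^2}\le\rho_j,
\qquad\text{and hence}\qquad\rho_j^2\le\frac{10^7\,2^jM^2}{\tau_j}.\]
The last inequality also holds if $\tau_j<1$, since $\rho_j\le100M$. As $M^2\le r^2n_\ell$, we conclude that $\rho_j\le4^jr/2$ for all $j$.

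The choice of $F_j$ gives $|F_{j+1}|-|F_j|\le\tau_j\rho_{j+1}$. Also, $F_j=E_\ell\cap S$ once $\tau_j<1$. Therefore
\begin{equation}\label{eq:few}
|(E_\ell\cap S)\setminus F_0|\le\sum_{j\ge0}\tau_j\rho_{j+1}\le1.6\cdot10^8\,n_\ell r.
\end{equation}
The vectors indexed by $F_0$ generate a lattice of rank $\rho_0\le r/2$, so its image in $\bar\Gamma$ is generated by at most $r/2$ elements. On the other hand, $\bar\Gamma$ maps onto $\Z_{y_r}^r$, and $n_{\ell-1}<y_r$. So every subgroup of $\bar\Gamma$ that contains $n_{\ell-1}\bar\Gamma$ needs at least $r$ generators. Each of the $C_0n_\ell$ subsequences of $E_\ell$ thus has at least $r/2$ terms in $S\setminus F_0$. This contradicts~\eqref{eq:few}.
\end{proof}

It remains to find such a sequence inside a labelled digraph. We use the following case of the matroid version of Haxell's matching theorem proved in~\cite{CKMS}.

\begin{lemma}[{\cite[Lemma~3.2]{CKMS}}]\label{lem:match}
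Let the hyperedges of a $3$-uniform multi-hypergraph be labelled by elements of a matroid of rank $d\ge1$. Then either the labels of some $d$ disjoint hyperedges form a basis, or there are $k\ge1$ and a set $U$ of at most $5(k-1)$ vertices such that the labels of the hyperedges disjoint from $U$ have rank $d-k$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:cycles}]
Choose a chain $1=n_0\mid n_1\mid\dots\mid n_t$ with prime ratios that passes through all invariant factors of $\Gamma$ and ends at its exponent. Let $\Omega$ count prime factors with multiplicity. For a subgroup $K$ of $\Gamma$, put
\[\Phi(K)=C_0\sum_{\ell=1}^tn_\ell\,\Omega(|n_{\ell-1}K|).\]
An invariant factor $n_s$ contributes $C_0\sum_{\ell\le s}n_\ell(s-\ell+1)\le4C_0n_s$ to $\Phi(\Gamma)$. Thus $\Phi(\Gamma)\le8C_0\mathsf d^*(\Gamma)$, and it suffices to prove $n(\Gamma)\le5\Phi(\Gamma)+3$.

Let $w$ be an arc-labelling of the complete digraph of this order. As in~\cite{CKMS}, give each ordered triple of distinct vertices the value
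\[\gamma(x,y,z)=w(x,y)+w(y,z)-w(x,z).\]
For a vertex set $X$, let $\Gamma_X$ be the subgroup generated by the values of the triples in $X$. Choose a minimal set $X$ with $|X|\ge5\Phi(\Gamma_X)+3$. If $\Gamma_X=0$, then any triple in $X$ gives $w(y,z)+w(z,y)=\gamma(x,y,z)+\gamma(x,z,y)=0$, and we are done. So assume that $\Gamma_X\ne0$.

Put $A_\ell=n_{\ell-1}\Gamma_X$. For each $1\le\ell\le t$, each $1\le j\le C_0n_\ell$ and each prime $p$ dividing $|\Gamma|$, take a copy of the linear matroid of the $\mathbb F_p$-space $A_\ell/pA_\ell$. The direct sum of these matroids has rank $d$, where $1\le d\le\Phi(\Gamma_X)$. For each ordered triple in $X$ and each summand $(\ell,j,p)$, create a hyperedge on that triple, labelled by the image of $n_{\ell-1}\gamma(x,y,z)$ in that summand. Apply Lemma~\ref{lem:match}.

Suppose that its second outcome occurs, and let $K=\Gamma_{X\setminus U}$. In the summand $(\ell,j,p)$, the remaining labels span the image of $n_{\ell-1}K$. Summed over $p$, the codimensions of these images are at most $\Omega([A_\ell:n_{\ell-1}K])$. Hence $1\le k\le\Phi(\Gamma_X)-\Phi(K)$. It follows that $X\setminus U$ is a proper subset of $X$ with $|X\setminus U|\ge5\Phi(K)+3$, contrary to minimality.

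So we obtain disjoint triples $(x_i,y_i,z_i)$, $1\le i\le d$, whose labels form a basis. Fix $(\ell,j)$ and consider the triples assigned to the summands $(\ell,j,p)$. Their values, multiplied by $n_{\ell-1}$, span $A_\ell/pA_\ell$ for every $p$, and so generate $A_\ell$. Lemma~\ref{lem:general} now shows that the values of all $d$ triples form an additive basis of $\Gamma_X$.

Consider the directed cycle $x_1z_1x_2z_2\cdots x_dz_dx_1$. Its label sum equals the sum of $\gamma(y_1,u,u')$ over its arcs $(u,u')$, so it lies in $\Gamma_X$. Inserting $y_i$ between $x_i$ and $z_i$ adds $\gamma(x_i,y_i,z_i)$ to this sum. A suitable set of insertions therefore produces a zero-sum directed cycle.
\end{proof}

\end{document}
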